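\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumitem}
\usepackage[colorlinks,citecolor=red,urlcolor=red]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Fractional diffusion equations below the roughness threshold]{Stochastic fractional diffusion equations with Gaussian noise below the roughness threshold}
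\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 60H15; Secondary 60F05, 60G22, 60K35, 26A33}
\keywords{Stochastic partial differential equation, rough noise, variance renormalisation, stochastic wave equation, Mittag-Leffler function, continuum voter model}

\begin{abstract}
We study the equation
\[
\big(\partial^\beta+(-\Delta)^{\alpha/2}\big)u=\lambda\, I_{0+}^\gamma\big[\sigma(u)\dot W\big],\qquad t>0,\ x\in\R,
\]
where $\dot W$ is white in time and fractional in space with index $H$. For linear $\sigma$ it is known to be solvable exactly when $H$ exceeds a threshold $H_c$, which equals $1/4$ for the heat and wave equations. We find the limits of the mollified equation for $H\le H_c$ in two regimes.

First, if $\lambda\to0$ at the right rate, the solutions converge to an equation driven by a new space-time white noise with coefficient $\sigma'(u)\sqrt{\cA[u]}$, up to a constant. Depending on $(\alpha,\beta,\gamma)$, the functional $\cA$ is local, has memory, is carried by the light cone, or is of mean-field type. In particular, the wave equation converges to a wave equation coupled with two transport equations.

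Second, for the heat equation with $0<H\le1/4$ we keep $\lambda$ fixed and renormalise nothing. A solution that starts between two consecutive zeros of $\sigma$ converges to the continuum voter model. If there is a zero on one side only, the solution collapses onto it. If there is no zero, the solution explodes instantly.
\end{abstract}

\maketitle
{\hypersetup{linkcolor=black}\tableofcontents}

\section{Introduction}

The subject of this paper is the stochastic fractional diffusion equation (FDE)
\begin{equation}\label{e:fde}
\begin{cases}
\big(\partial^\beta+(-\Delta)^{\alpha/2}\big)u(t,x)=\lambda\, I_{0+}^\gamma\big[\sigma(u(t,x))\dot W(t,x)\big], & t>0,\ x\in\R,\\
u(0,\cdot)=a_0, & \text{if }\beta\in(0,1],\\
u(0,\cdot)=a_0,\quad \partial_tu(0,\cdot)=a_1, & \text{if }\beta\in(1,2],
\end{cases}
\end{equation}
with $\alpha>0$, $\beta\in(0,2]$, $\gamma\ge0$ and constants $a_0,a_1$. The Riemann--Liouville integral $I^\gamma_{0+}$ is convolution in time with $t^{\gamma-1}/\Gamma(\gamma)$, and is the identity for $\gamma=0$. The Caputo derivative is $\partial^\beta=I_{0+}^{\lceil\beta\rceil-\beta}\partial_t^{\lceil\beta\rceil}$. The choices $(\alpha,\beta,\gamma)=(2,1,0)$ and $(2,2,0)$ give the stochastic heat equation (SHE) and the stochastic wave equation (SWE). The Gaussian noise $\dot W$ is white in time, and its spatial spectral density is $|\xi|^{1-2H}$ with $H<1/2$.

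For $\sigma(u)=u$ and $a_0>0$, $a_1\ge0$, Guo, Song and Song \cite[Section 3]{GSS} proved that \eqref{e:fde} has a square integrable solution if and only if
\begin{equation}\label{e:Hc}
H>H_c:=\frac{3-m}{4},\qquad
m:=\begin{cases}2\alpha+\frac\alpha\beta\min(2\gamma-1,0), & \text{if }\beta<2,\\ \alpha\min(1+\gamma,2), & \text{if }\beta=2.\end{cases}
\end{equation}
We assume throughout that $1<m<3$, which means exactly that $0<H_c<1/2$. Our aim is to find out what becomes of \eqref{e:fde} when $H\le H_c$. We first review what is known on either side of the threshold.

For SHE and SWE one has $H_c=1/4$, and the solution theory for rough noise stops at this value. Balan, Jolis and Quer-Sardanyons \cite{BJQ1} treated affine $\sigma$ for $H>1/4$, and showed in \cite{BJQ2} that the restriction is necessary for the linear SWE. Nonlinear coefficients were handled in the same range by Hu, Huang, L\^e, Nualart and Tindel \cite{HHLNT} and Hu and Wang \cite{HW} for SHE, and by Liu, Hu and Wang \cite{LHW} for SWE. FDEs with space-time white noise were studied in \cite{CHN,CGS}. The obstruction at $H_c$ comes from the product $\sigma(u)\dot W$: the equation with additive noise still has a continuous solution there.

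Below the threshold, Hairer \cite{Hairer} discovered that the KPZ equation driven by $\e^{3/4}$ times a mollified derivative of white noise converges to the KPZ equation driven by a new white noise. Gerencs\'er and Toninelli \cite{GT} obtained a related Gaussian limit. For equations covered by regularity structures, Hairer predicted that such a \emph{variance renormalisation} leads to an equation of the same class with white noise. Gerencs\'er and Hsu \cite{GH} confirmed this for the generalised parabolic Anderson model. Li, Li, Oh and Tzvetkov \cite{LLOT} studied the Benjamin--Bona--Mahony equation. The work closest to ours is by Dareiotis and Gerencs\'er \cite{DG}. They used stochastic analysis to prove that the nonlinear SHE with the derivative of white noise ($H=-1/2$) and $\lambda=\e^{3/4}$ converges to SHE with white noise and coefficient $c\,\sigma'\sigma$. We are not aware of a corresponding result for SWE or for time-fractional equations, or of a limit theorem for $H\le 1/4$ with fixed $\lambda$.

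We prove two theorems. Theorem \ref{th:weak} gives the variance renormalisation of the whole family \eqref{e:fde}. It covers every $H\le H_c$, as well as the solutions of \cite{GSS} when $H\downarrow H_c$. The limit is
\[
\big(\partial^\beta+(-\Delta)^{\alpha/2}\big)u=I_{0+}^\gamma\big[\sigma'(u)\sqrt{K\cA[u]}\,\dot B\big],
\]
where $\dot B$ is a space-time white noise, $K$ is a constant and $\cA[u]$ is an explicit average of $\sigma(u)^2$. This average is local exactly when $\beta<2$ and $\gamma\le1/2$. In the remaining cases the limit is an equation of a new kind, so the ``same class'' principle does not extend to them. For SWE the limit is the system
\begin{equation}\label{e:system}
(\partial_t^2-\partial_x^2)u=\sigma'(u)\sqrt{e_++e_-}\;\dot B,\qquad (\partial_t\pm\partial_x)e_\pm=\tfrac K4\,\sigma(u)^2,\qquad e_\pm(0,\cdot)=0 .
\end{equation}
The reason is that the noise creates small oscillations of high frequency in $u$, and these later resonate with the noise. A dissipative equation destroys the oscillations at once, while a wave equation transports them. We keep track of their energy by a defect measure, in the spirit of G\'erard \cite{Gerard}. The proof needs no semigroup and no positivity of the fundamental solution.

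Theorem \ref{th:fixed} concerns SHE with $0<H\le1/4$ and \emph{fixed} $\lambda$, that is, the equation of \cite{HHLNT,HW} as it stands. We show that it has a nontrivial limit whenever the solution is confined between two consecutive zeros of $\sigma$. The limit takes only those two values and is the continuum voter model. It does not depend on $H$, $\lambda$, the mollifier or the shape of $\sigma$. For example, the solution of
\[
\partial_tu=\partial_x^2u+u(1-u)\dot W,\qquad u(0,\cdot)=\one_{(-\infty,0]},
\]
becomes a sharp step whose position is a Brownian motion. The voter model is known as the infinite rate limit of the Wright--Fisher equation with white noise \cite{Tribe,HOV}. Here the rate is finite, and the roughness of the noise alone produces it. The theorem also settles the cases of one zero and of no zero.

We do not treat noise that is fractional in time, and the result for fixed $\lambda$ is limited to SHE.

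Section \ref{se:pre} introduces the noise and the fundamental solution. The two theorems are stated and proved in Sections \ref{se:weak} and \ref{se:fixed}, which can be read independently of each other. Appendix \ref{ap} contains the kernel computations.

\medskip
We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$ and $\langle\cdot,\cdot\rangle$ for the pairing in space. We set $\hat f(\xi)=\int e^{-i\xi x}f(x)\ud x$ and $\Delta_hf(x)=f(x+h)-f(x)$. Both operations act on the space variable. Constants $C$ may change from line to line. They never depend on the approximation parameters $n$ and $\e$.

\section{Preliminaries}\label{se:pre}

\subsection{The noise and stochastic integrals}

Let $\Pi$ be a symmetric signed measure on $\R\setminus\{0\}$. Let $\psi$ be a finite even function, nondecreasing on $[0,\infty)$. Suppose that
\begin{equation}\label{e:q}
q(\xi):=\int|e^{ih\xi}-1|^2\,\Pi(\ud h)\ge0,\qquad \int|e^{ih\xi}-1|^2\,|\Pi|(\ud h)\le\psi(\xi).
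\end{equation}
The noise $W$ with spectral density $q$ is the cylindrical Brownian motion associated with the seminorm
\begin{equation}\label{e:qnorm}
\|f\|_q^2:=\frac1{2\pi}\int_\R|\hat f(\xi)|^2q(\xi)\,\ud\xi=\iint|\Delta_hf(y)|^2\,\ud y\,\Pi(\ud h).
\end{equation}
Stochastic integrals are It\^o integrals. From now on the coupling constant $\lambda$ is included in $q$. Averaging the second part of \eqref{e:q} over $\xi\in[0,2/r]$ gives
\begin{equation}\label{e:trunc}
|\Pi|(\{|h|\ge r\})\le\psi(2/r).
\end{equation}

\begin{example}\label{ex:frac}
Fix an even $\varrho\in C_c^\infty(\R)$ with integral one. Fractional noise, mollified at scale $\e$ and multiplied by $\lambda$, has
\begin{equation}\label{e:qfrac}
q(\xi)=\lambda^2|\xi|^{1-2H}\hat\varrho(\e\xi)^2 .
\end{equation}
For $\e>0$ this makes sense for every real $H<1/2$. The spatial covariance $R$, defined by $\hat R=q$, is smooth, has integral zero, and satisfies
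\begin{equation}\label{e:R}
|R(h)|\le C\lambda^2(\e+|h|)^{2H-2}.
\end{equation}
So \eqref{e:q} holds with the finite measure $\Pi(\ud h)=-\frac12R(h)\ud h$ and with
\[
\psi(\xi)=C\lambda^2\e^{2(H\wedge0)}\big(|\xi|\wedge\e^{-1}\big)^{1-2(H\vee0)}.
\]
For $\e=0$ and $0<H<1/2$, it holds with $\Pi$ a positive multiple of $|h|^{2H-2}\ud h$ and $\psi=q$.
\end{example}

We call a predictable field $F$ \emph{homogeneous} if the joint law of $(F,W)$ is invariant under spatial shifts. As in \cite{BJQ1,HHLNT}, we control such a field together with its increments. For $p\ge2$ and $T>0$, put
\[
[F(t)]_p^2=\int\|\Delta_hF(t,0)\|_p^2\,|\Pi|(\ud h),\qquad N_p(F)=\sup_{t\le T}\big(\|F(t,0)\|_p+[F(t)]_p\big).
\]
Let $\cK$ be the Hilbert space of functions on $[0,T]\times\R$ with $\|f\|_\cK^2=\int_0^T\!\int(1+\psi)|\hat f|^2\,\ud\xi\,\ud s$.

\begin{lemma}\label{le:int}
Let $F$ be homogeneous with $N_p(F)<\infty$ for all $p$. For $f\in\cK$,
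\begin{equation}\label{e:single}
\Big\|\int_0^T\!\!\int_\R fF\,\ud W\Big\|_p^2\le C_p\int_0^T\!\!\int_\R\Big(\psi(\xi)\|F(s,0)\|_p^2+[F(s)]_p^2\Big)|\hat f(s,\xi)|^2\,\ud\xi\,\ud s .
\end{equation}
The iterated integral
\[
\cI(\kappa)=\int_0^T\!\!\int_\R\Big(\int_0^s\!\!\int_\R\kappa(s,y,r,z)F(r,z)W(\ud r,\ud z)\Big)F(s,y)W(\ud s,\ud y)
\]
extends from finite sums of tensor products to $\cK\otimes\cK$, and
\begin{equation}\label{e:double}
\|\cI(\kappa)\|_2\le CN_4(F)^2\|\kappa\|_{\cK\otimes\cK}.
\end{equation}
The constants do not depend on the noise.
\end{lemma}

\begin{proof}
For any $G$ we have $\Delta_h(GF)=F(\cdot+h)\Delta_hG+G\Delta_hF$. Hence
\begin{equation}\label{e:prod}
\|GF\|_q^2\le2\iint\Big(F(y+h)^2|\Delta_hG(y)|^2+G(y)^2|\Delta_hF(y)|^2\Big)\ud y\,|\Pi|(\ud h).
\end{equation}
Take $G=f(s,\cdot)$. The Burkholder--Davis--Gundy inequality, Minkowski's inequality in $L^{p/2}(\Omega)$ and Plancherel's identity give \eqref{e:single}.

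Now let $G(s,y)$ be the inner integral in $\cI(\kappa)$. By \eqref{e:single}, $\|G(s,y)\|_4\le CN_4(F)\|\kappa(s,y,\cdot)\|_\cK$. The same bound holds with $\Delta_h$ applied in $y$ on both sides. Take expectations in \eqref{e:prod}, and use the Cauchy--Schwarz inequality and then Plancherel's identity in $y$. This gives \eqref{e:double}.
\end{proof}

We also use Bochner's theorem. A stationary, mean square continuous process $G$ on $\R$ has a spectral measure $S_G$ of mass $\|G(0)\|_2^2$, and for $f\in L^1(\R)$,
\begin{equation}\label{e:bochner}
\|\langle f,G\rangle\|_2^2=\int|\hat f|^2\,\ud S_G\le\|\hat f\|_{L^\infty}^2\|G(0)\|_2^2 .
\end{equation}

\subsection{The fundamental solution}

Let $E_{a,b}(z)=\sum_{k\ge0}z^k/\Gamma(ak+b)$ be the Mittag-Leffler function. The fundamental solution $Y$ of \eqref{e:fde} is given by (see \cite[Appendix C]{CGS})
\begin{equation}\label{e:Y}
\hat Y_t(\xi)=t^{\beta+\gamma-1}E_{\beta,\beta+\gamma}(-t^\beta|\xi|^\alpha)=\omega^{1-\beta-\gamma}g(\omega t),
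\end{equation}
where $\omega=|\xi|^{\alpha/\beta}$ and $g(r)=r^{\beta+\gamma-1}E_{\beta,\beta+\gamma}(-r^\beta)$. We set $Y_t=0$ for $t\le0$. By \cite[(1.8.28) and (1.8.31)]{KST}, as $r\to\infty$,
\begin{equation}\label{e:g}
g(r)=\frac{r^{\gamma-1}}{\Gamma(\gamma)}+\one_{\{\beta=2\}}\sin\Big(r-\frac{\pi\gamma}2\Big)+O(r^{\gamma-1-\beta}),
\end{equation}
with $1/\Gamma(0)=0$. The assumption $m>1$ implies $\beta+\gamma>1/2$, so $g^2$ is integrable near zero. Define the integrable weight
\[
w(\xi)=\begin{cases}(1+|\xi|)^{-m}\log(e+|\xi|), & \text{if }\beta<2\text{ and }\gamma=1/2,\\ (1+|\xi|)^{-m}, & \text{otherwise}.\end{cases}
\]
Lemma \ref{le:kernel} shows that
\begin{equation}\label{e:w}
\int_0^T\hat Y_s(\xi)^2\,\ud s\le C\,w(\xi).
\end{equation}

\section{The weak coupling limit}\label{se:weak}

We work with a general sequence of noises $W_n$, with data $(q_n,\Pi_n,\psi_n)$ as in \eqref{e:q}, such that
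\begin{equation}\label{e:N}
\psi_n(\xi)\to0\ \text{ for every }\xi,\qquad\sup_n\int_\R\psi_n^2\,w\,\ud\xi<\infty,\qquad\frac1{2\pi}\int_\R q_n^2\,w\,\ud\xi\to K .
\end{equation}
On the coefficient we assume one of the following:
\begin{enumerate}[label=(S\arabic*)]
\item $\sigma$ is affine;
\item $\sigma$ and $\sigma'$ are bounded and Lipschitz, and every $\Pi_n$ is a finite measure.
\end{enumerate}
Put $J_0(t)=a_0+a_1t$, where $a_1=0$ if $\beta\le1$.

\begin{definition}
A solution of \eqref{e:fde} with noise $W_n$ is a homogeneous field $u_n$ such that $N_p(u_n)<\infty$ for all $p$ and $T$, and
\begin{equation}\label{e:mild}
u_n(t,x)=J_0(t)+\int_0^t\!\!\int_\R Y_{t-s}(x-y)\sigma(u_n(s,y))\,W_n(\ud s,\ud y).
\end{equation}
\end{definition}

There is exactly one solution, by Proposition \ref{pr:bounds} below. To describe its limit, we divide the parameters into four cases and define a functional $\cA$ in each.

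\begin{enumerate}
\item[(L)] \emph{Local case}: $\beta<2$ and $\gamma\le1/2$. Here
\[
\cA[u](t,x)=c\,\sigma(u(t,x))^2,
\]
with $c=\int_0^\infty g(r)^2\ud r$ if $\gamma<1/2$, and $c=\alpha/(\pi\beta)$ if $\gamma=1/2$.
\item[(M)] \emph{Memory case}: $\beta<2$ and $\gamma>1/2$, or $\beta=2$ and $\alpha<2$. Here
\[
\cA[u](t,x)=\int_0^ta(s)\,\sigma(u(t-s,x))^2\,\ud s,
\]
with $a=1/2$ if $\beta=2$ and $\gamma<1$, with $a=3/2$ if $\beta=2$ and $\gamma=1$, and with $a(s)=s^{2\gamma-2}/\Gamma(\gamma)^2$ otherwise.
\item[(C)] \emph{Light cone case}: $\beta=\alpha=2$. Here
\[
\cA[u](t,x)=\frac14\int_0^t\Big(\sigma(u(t-s,x-s))^2+\sigma(u(t-s,x+s))^2\Big)\ud s .
\]
\item[(F)] \emph{Mean-field case}: $\beta=2$ and $\alpha>2$. Here
\[
\cA[u](t,x)=\frac12\int_0^t\E\big[\sigma(u(s,x))^2\big]\ud s .
\]
\end{enumerate}
In (C) and (F), the standing assumption $m<3$ forces $\gamma<1/2$.

In the first three cases $\cA[u]=\mu*\sigma(u)^2$. The convolution is in space and time, fields are extended by zero to negative times, and $\mu(\ud s,\ud y)$ is respectively
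\begin{equation}\label{e:mu}
c\,\delta_{(0,0)},\qquad a(s)\,\ud s\,\delta_0(\ud y),\qquad\tfrac14\,\ud s\,(\delta_s+\delta_{-s})(\ud y).
\end{equation}

\begin{theorem}\label{th:weak}
Assume \eqref{e:N}, and (S1) or (S2). Let $\dot B$ be a space-time white noise. The equation
\begin{equation}\label{e:limit}
u(t,x)=J_0(t)+\int_0^t\!\!\int_\R Y_{t-s}(x-y)\,\sigma'(u(s,y))\sqrt{K\cA[u](s,y)}\;B(\ud s,\ud y)
\end{equation}
has a unique predictable solution with $\sup_{t\le T,\,x\in\R}\|u(t,x)\|_2<\infty$ for all $T$. As $n\to\infty$, $u_n$ converges in law to $u$ in $C([0,\infty)\times\R)$ with the topology of locally uniform convergence. All joint moments converge as well.
\end{theorem}

\begin{corollary}\label{co:frac}
Let $\hat\lambda>0$. For the noise \eqref{e:qfrac}, the conclusion of Theorem \ref{th:weak} holds in each of the following limits.
\begin{enumerate}[label=(\roman*)]
\item $H<H_c$, $\e\to0$ and $\lambda=\hat\lambda\e^{H_c-H}$. Then $K=\frac{\hat\lambda^4}\pi\int_0^\infty r^{4(H_c-H)-1}\hat\varrho(r)^4\ud r$.
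\item $H=H_c$, $\e\to0$ and $\lambda=\hat\lambda|\log\e|^{-1/4}$. Then $K=\hat\lambda^4/\pi$.
\item $\sigma$ is affine, $\e=0$, $H\downarrow H_c$ and $\lambda=\hat\lambda(H-H_c)^{1/4}$. Then $K=\hat\lambda^4/(4\pi)$.
\end{enumerate}
If $\beta<2$ and $\gamma=1/2$, then $\lambda$ needs one more factor $|\log\e|^{-1/4}$ in (i) and (ii), and one more factor $(H-H_c)^{1/4}$ in (iii). The three values of $K$ are then multiplied by $1$, $1/2$ and $1/4$.
\end{corollary}

\begin{proof}
We have $2-4H-m=4(H_c-H)-1$, and direct integration gives the stated limits of $\frac1{2\pi}\int q^2w$. The functions $\psi$ of Example \ref{ex:frac} tend to zero pointwise, because $H_c>0$. They satisfy $\int\psi^2w\le C\int q^2w$, because $1<m<3$ and $\hat\varrho(0)=1$.
\end{proof}

\begin{remark}[Comparison with known results]\hfill
\begin{enumerate}
\item For SHE, $c=1/2$. After a predictable change of sign of $B$, the limit is $\partial_tu=\partial_x^2u+\sqrt{K/2}\,(\sigma'\sigma)(u)\dot B$. For $H=-1/2$ the coupling is $\e^{3/4}$. This is the case treated in \cite{DG}; see also \cite{Hairer}.
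\item For SWE, \eqref{e:limit} is the system \eqref{e:system}. If $\sigma(u)=u$, $a_0=1$ and $a_1=0$, It\^o's isometry and $\|Y_s\|_{L^2}^2=s/2$ give
\[
\E[u(t,x)^2]=\sum_{j\ge0}\frac{(Kt^3/4)^j}{(3j)!}.
\]
For $K>0$ the variance is thus of order $t^3$ at small times. The solution of SWE with white noise and a Lipschitz coefficient $\tilde\sigma$ has variance asymptotic to $\tilde\sigma(1)^2t^2/4$, or is constant if $\tilde\sigma(1)=0$. So the limit solves no equation of that form.
\item For $\sigma(u)=u$, part (iii) describes the solution of \cite{GSS} at the boundary of its range of existence. In case (F) the limit is a Gaussian field, although the noise in \eqref{e:fde} is multiplicative.
\end{enumerate}
\end{remark}

We prepare the proof with two consequences of \eqref{e:N}:
\begin{equation}\label{e:small}
\int_\R\psi_nw\,\ud\xi\to0,\qquad\sup_\xi\,\psi_n(\xi)(1+\psi_n(\xi))w(\xi)\to0 .
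\end{equation}
Indeed, $\psi_n\to0$ uniformly on $[-L,L]$ by monotonicity. Outside this interval the integral is at most $C(\int_{|\xi|>L}w)^{1/2}$. For $\xi>L$ we have $\psi_n(\xi)^2w(\xi)\le C\xi^{-1}\int_\xi^{2\xi}\psi_n^2w\le C/L$, and $\psi_nw\le C(\psi_n^2w)^{1/2}$.

Fix $T$ and write $k_j(s)=\int\psi_n^j\hat Y_s^2\,\ud\xi$ for $j=0,1,2$. The function $k_0$ does not depend on $n$. By \eqref{e:w}, \eqref{e:N} and \eqref{e:small},
\begin{equation}\label{e:k}
\int_0^Tk_0<\infty,\qquad\int_0^Tk_1\to0,\qquad\int_0^Tk_2\le C .
\end{equation}

\begin{proposition}\label{pr:bounds}
Equation \eqref{e:mild} has a unique solution. There is $\delta\in(0,1)$ such that, for all $p\ge2$ and $T>0$,
\begin{equation}\label{e:bounds}
N_p(u_n)\le C,\qquad\|u_n(z)-u_n(z')\|_p\le C|z-z'|^\delta\quad\text{for }z,z'\in[0,T]\times\R .
\end{equation}
\end{proposition}

\begin{proof}
For $b>0$ and homogeneous $F$, put
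\[
|F|_0=\sup_{t\le T}e^{-bt}\|F(t,0)\|_p,\qquad|F|_1=\sup_{t\le T}e^{-bt}[F(t)]_p,\qquad\eta_j=\int_0^Te^{-2bs}k_j(s)\,\ud s .
\]
Let $\mathcal YF$ be the stochastic integral in \eqref{e:mild} with $F$ in place of $\sigma(u_n)$. Apply \eqref{e:single} to the kernels $Y$ and $\Delta_hY$, and integrate the second bound against $|\Pi_n|(\ud h)$. We get
\[
|\mathcal YF|_0^2\le C\big(\eta_1|F|_0^2+\eta_0|F|_1^2\big),\qquad|\mathcal YF|_1^2\le C\big(\eta_2|F|_0^2+\eta_1|F|_1^2\big),
\]
with $C$ independent of $b$. Here $\eta_2\le C$ and $\eta_1\le\sqrt{\eta_0\eta_2}$. So the norm $|F|_*^2=|F|_0^2+\sqrt{\eta_0}\,|F|_1^2$ satisfies
\begin{equation}\label{e:contr}
|\mathcal YF|_*^2\le C\sqrt{\eta_0}\,|F|_*^2 .
\end{equation}
Moreover $\eta_0\to0$ as $b\to\infty$, and $\eta_0$ does not depend on $n$.

Under (S1), the Picard map is therefore a contraction for $|\cdot|_*$ when $b$ is large. Under (S2) we have $|F|_1^2\le4|\Pi_n|(\R)|F|_0^2$, so the Picard map is a contraction for $|\cdot|_0$ when $b$ is large, depending on $n$. This gives existence and uniqueness. In both cases $|\sigma(u_n)|_*\le C(1+|u_n|_*)$. The first bound in \eqref{e:bounds} then follows from \eqref{e:contr}, with $b$ independent of $n$.

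For $z=(t,x)$ and $z'=(t',x')$, let $f=Y_{t-\cdot}(x-\cdot)-Y_{t'-\cdot}(x'-\cdot)$. By the Cauchy--Schwarz inequality and \eqref{e:k},
\[
\|f\|_\cK^2\le C\Big(\int_0^T\!\!\int_\R(1+\psi_n)^2|\hat f|^2\Big)^{1/2}\|f\|_{L^2}\le C\|f\|_{L^2}.
\]
The second bound now follows from \eqref{e:single} and Lemma \ref{le:kernel}(ii).
\end{proof}

The main step is the computation of the quadratic variation. Let $F_n=\sigma(u_n)$; it also satisfies \eqref{e:bounds}. Let $q_n(D)$ be the Fourier multiplier with symbol $q_n$, and define
\begin{equation}\label{e:mun}
\mu_n(s,y)=\big(q_n(D)Y_s(y)\big)^2,\qquad A_n=\mu_n*F_n^2 .
\end{equation}
By \eqref{e:k}, $\mu_n$ has bounded mass on $[0,T]\times\R$. Hence $\|A_n(t,x)\|_p\le C$ for $t\le T$.

\begin{proposition}\label{pr:qv}
For $\varphi\in C_c^\infty(\R)$ and $t>0$,
\[
\E\,\Big|\,\|\varphi F_n(t)\|_{q_n}^2-\int_\R\varphi(x)^2\sigma'(u_n(t,x))^2A_n(t,x)\,\ud x\,\Big|\to0 .
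\]
\end{proposition}

\begin{proof}
We take $T=t$ and drop the index $n$. We write $X\approx X'$ if $\E|X-X'|\to0$. Put
\[
Q(x)=\int\big(\Delta_hu(t,x)\big)^2\,\Pi(\ud h),\qquad\text{so that}\quad\|Q(x)\|_2\le[u(t)]_4^2\le C .
\]

\emph{Step 1. The chain rule.} At time $t$,
\[
\Delta_h(\varphi F)=\varphi\,\sigma'(u)\Delta_hu+\varphi\,O(|\Delta_hu|^2)+F(\cdot+h)\Delta_h\varphi .
\]
We measure the three terms in $L^2(\PP\otimes\ud x\otimes|\Pi|)$. The first is bounded. The squared norm of the third is at most $C\int\psi|\hat\varphi|^2\le C\int\psi w$, which tends to zero. By \eqref{e:bounds} and \eqref{e:trunc}, the squared norm of the second is at most
\[
C\int\|\Delta_hu(t,0)\|_4^4\,|\Pi|(\ud h)\le Cr^{2\delta}+C\psi(2/r)
\]
for every $r>0$, so it also tends to zero. By \eqref{e:qnorm},
\[
\|\varphi F(t)\|_q^2\approx\int_\R\varphi(x)^2\sigma'(u(t,x))^2Q(x)\,\ud x .
\]

It now suffices to prove that
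\begin{equation}\label{e:goal}
\langle\chi,Q\rangle\approx\langle\chi,A(t)\rangle\qquad\text{for all }\chi\in C_c^\infty(\R).
\end{equation}
To see this, split $\varphi^2$ by a smooth partition of unity of mesh $r$. On each piece, replace the bounded field $\sigma'(u(t,x))^2$ by its value at one point. Since $Q$ and $A$ are bounded in $L^2(\Omega)$, the total error in $L^1(\Omega)$ is at most $Cr^\delta$. Apply \eqref{e:goal} to each piece, and then let $r\to0$.

\emph{Step 2. The martingale part.} Let $f_{x,h}(s,y)=(\Delta_hY_{t-s})(x-y)$. By It\^o's formula,
\[
\big(\Delta_hu(t,x)\big)^2=\int_0^t\|f_{x,h}(s)F(s)\|_q^2\,\ud s+2\,\cI(f_{x,h}\otimes f_{x,h}).
\]
We integrate against $\chi(x)\,\ud x\,\Pi(\ud h)$. The last term becomes $2\cI(\kappa)$, where
\[
\kappa=\iint\chi(x)\,f_{x,h}\otimes f_{x,h}\,\ud x\,\Pi(\ud h).
\]
This is a Bochner integral in $\cK\otimes\cK$, because $\int\|f_{x,h}\|_\cK^2|\Pi|(\ud h)\le\int_0^t(k_1+k_2)$. Its Fourier transform satisfies
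\[
|\hat\kappa(s,\xi,r,\eta)|\le|\hat\chi(\xi+\eta)|\sqrt{\psi(\xi)\psi(\eta)}\;|\hat Y_{t-s}(\xi)\hat Y_{t-r}(\eta)| .
\]
With $v=\psi(1+\psi)w$, it follows from \eqref{e:w} and \eqref{e:small} that
\[
\|\kappa\|_{\cK\otimes\cK}^2\le C\iint|\hat\chi(\xi+\eta)|^2v(\xi)v(\eta)\,\ud\xi\,\ud\eta\le C\|\chi\|_{L^2}^2\|v\|_{L^1}\|v\|_{L^\infty}\to0 .
\]
Hence $\cI(\kappa)\approx0$ by \eqref{e:double}.

\emph{Step 3. The bracket part.} Write $\Delta_l(f_{x,h}F)=F\Delta_lf_{x,h}+f_{x,h}(\cdot+l)\Delta_lF$. In the space $L^2(\PP\otimes\ud s\otimes\ud y\otimes|\Pi|(\ud h)\otimes|\Pi|(\ud l))$, the squared norms of the two terms are at most $C\int_0^tk_2$ and $C\int_0^tk_1$. The first is bounded and the second tends to zero, uniformly in $x$. Using \eqref{e:qnorm}, the symmetry of $\Pi$ and Step 2, we obtain
\[
\langle\chi,Q\rangle\approx\langle\chi,(\tilde\mu*F^2)(t)\rangle,\qquad\tilde\mu(s,y):=\iint\big(\Delta_l\Delta_hY_s(y)\big)^2\,\Pi(\ud h)\Pi(\ud l).
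\]

\emph{Step 4. Replacing $\tilde\mu$ by $\mu_n$.} Fix a frequency $\theta$, and put $\xi'=\xi+\theta$ and
\[
b=\int(e^{ih\xi'}-1)(e^{-ih\xi}-1)\,\Pi(\ud h).
\]
The Fourier transform of $\tilde\mu(s,\cdot)-\mu_n(s,\cdot)$ at $\theta$ equals
\[
\frac1{2\pi}\int_\R\hat Y_s(\xi')\hat Y_s(\xi)\big(b^2-q(\xi)q(\xi')\big)\ud\xi .
\]
The Cauchy--Schwarz inequality for $|\Pi|$ gives
\[
|b|^2\le\psi(\xi)\psi(\xi'),\qquad|b-q(\xi)|^2\le\psi(\theta)\psi(\xi),\qquad|b-q(\xi')|^2\le\psi(\theta)\psi(\xi').
\]
Thus $|b^2-q(\xi)q(\xi')|\le2\psi(\xi)\sqrt{\psi(\theta)\psi(\xi')}$, and the Fourier transform is bounded by $\sqrt{\psi(\theta)k_1(s)k_2(s)}$. By \eqref{e:small}, $\psi\le Cw^{-1/2}$, so $|\hat\chi|\sqrt\psi$ is bounded uniformly in $n$. We apply \eqref{e:bochner} to $F(t-s)^2$ and integrate in $s$:
\[
\big\|\langle\chi,((\tilde\mu-\mu_n)*F^2)(t)\rangle\big\|_2\le C\int_0^t\sqrt{k_1(s)k_2(s)}\,\ud s\to0 .
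\]
This proves \eqref{e:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:weak}]
\emph{Step 1. The limit equation.} The quantity $\sqrt{\cA[u](t,x)}$ is an $L^2$ norm of $\sigma(u)$ with respect to a finite measure. By the triangle inequality,
\[
\big\|\sqrt{\cA[u](t,x)}-\sqrt{\cA[v](t,x)}\big\|_2\le C\sup_{s\le t,\,y\in\R}\|u(s,y)-v(s,y)\|_2 .
\]
Under (S1), $\sigma'$ is constant. Under (S2), $\cA$ is bounded and $\sigma'$ is bounded and Lipschitz. In both cases the same estimate holds for $\sigma'(u)\sqrt{\cA[u]}$. Since $k_0$ is locally integrable, Picard iteration gives a unique solution of \eqref{e:limit}. This holds in any filtration for which $B$ is a white noise. The solution is a measurable function of $B$ that commutes with spatial shifts. In particular its law is unique, and it is ergodic in space.

\emph{Step 2. Tightness.} Let $\mathcal D$ be a countable $\mathbb Q$-linear subspace of $C_c^\infty(\R)$ that is dense in $L^2(\R)$. Put $M_n(t,\varphi)=\int_0^t\int\varphi F_n\,\ud W_n$. By \eqref{e:single},
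\[
\|M_n(t,\varphi)-M_n(s,\varphi)\|_p\le C|t-s|^{1/2}.
\]
By Kolmogorov's criterion and \eqref{e:bounds}, the family $(u_n,(M_n(\cdot,\varphi))_{\varphi\in\mathcal D})$ is tight. Let $(u,M)$ be a subsequential limit in law.

We next find the limit of $A_n$. In cases (L), (M) and (C), Lemma \ref{le:mu} shows that $\mu_n\to K\mu$ weakly on $[0,t]\times\R$. Weak convergence is uniform over bounded equicontinuous families of test functions. We apply this to the functions $(s,y)\mapsto\E[ZF_n(t-s,x-y)^2]$ with $\|Z\|_2\le1$, and find that
\[
\|A_n(t,x)-K\cA[u_n](t,x)\|_2\to0\qquad\text{for }t>0 .
\]
The map $\cA$ is continuous on $C([0,\infty)\times\R)$ in these cases. We set $A=K\cA[u]$.

In case (F) the function $g$ is bounded, so $\hat Y_s^2\le Cw$ and
\begin{equation}\label{e:density}
\int_\R\mu_n(s,y)\,\ud y\le C\qquad\text{for }s\le T .
\end{equation}
Hence $A_n$ satisfies the H\"older bound in \eqref{e:bounds}. We add $A_n$ to the tight family and call its limit $A$.

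\emph{Step 3. The martingale problem.} All moments are bounded uniformly in $n$. Proposition \ref{pr:qv} and dominated convergence in time therefore show that $M(\cdot,\varphi)$ is a continuous martingale in the filtration of $(u,M,A)$, with quadratic variation
\[
\int_0^t\!\!\int_\R\varphi(x)^2V(s,x)^2\,\ud x\,\ud s,\qquad V:=\sigma'(u)\sqrt A .
\]
As $\E V^2$ is bounded on $[0,T]\times\R$, $M$ extends to an orthogonal martingale measure in the sense of \cite{Walsh}. Let $B'$ be an independent white noise, and set
\[
B=\one_{\{V\ne0\}}V^{-1}M+\one_{\{V=0\}}B' .
\]
By L\'evy's characterisation, $B$ is a space-time white noise, and $M=VB$.

Let $f=Y_{t-\cdot}(x-\cdot)$, and let $f'$ be a step function of time with values in $\mathcal D$. By \eqref{e:small} and \eqref{e:k}, $\iint\psi_n|\hat f-\hat f'|^2\to0$. So \eqref{e:single} gives
\[
\limsup_{n\to\infty}\Big\|u_n(t,x)-J_0(t)-\iint f'\,\ud M_n\Big\|_2\le C\|f-f'\|_{L^2}.
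\]
By Fatou's lemma the same bound holds for $(u,M)$. Letting $f'\to f$, we get
\begin{equation}\label{e:withA}
u(t,x)=J_0(t)+\int_0^t\!\!\int_\R Y_{t-s}(x-y)\,\sigma'(u(s,y))\sqrt{A(s,y)}\;B(\ud s,\ud y).
\end{equation}
In cases (L), (M) and (C), this is \eqref{e:limit}.

\emph{Step 4. Identification of $A$ in case (F).} We first show that
\begin{equation}\label{e:flat}
\|A_n(t,x)-A_n(t,0)\|_2\to0 .
\end{equation}
Divide $[0,t]$ into intervals of length at most $r$, and freeze the time argument of $F_n^2$ on each of them. The error is at most $Cr^\delta$. By \eqref{e:bochner}, the contribution of one interval $\mathcal J$ has squared norm
\[
\int_\R\Big|\int_{\mathcal J}\hat\mu_n(s,\theta)\,\ud s\Big|^2|e^{i\theta x}-1|^2\,S_n(\ud\theta),
\]
where $S_n$ is the spectral measure of the frozen field. The measures $S_n$ are bounded and tight, by \eqref{e:bounds}. By Lemma \ref{le:mu}, the inner integral is bounded and tends to zero uniformly on compact subsets of $\R\setminus\{0\}$. The factor $|e^{i\theta x}-1|^2$ is small near $\theta=0$. This proves \eqref{e:flat}, so $A(t,x)=A(t)$ does not depend on $x$.

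Let $\bar u$ solve \eqref{e:limit} with the noise $B$ of Step 3. Put
\[
\bar a(s)=\E[\sigma(\bar u(s,0))^2],\qquad\bar A(t)=\frac K2\int_0^t\bar a(s)\,\ud s,\qquad d(t)=\sup_x\|u(t,x)-\bar u(t,x)\|_2^2 .
\]
Write $G^{(L)}(x)=L^{-1}\int_0^LG(x+y)\,\ud y$, so that $A_n^{(L)}=\mu_n*(F_n^2)^{(L)}$. The triangle inequality in $L^2(\mu_n)$, homogeneity and \eqref{e:density} give
\[
\E\Big|\sqrt{A_n^{(L)}(t,0)}-\sqrt{(\mu_n*\bar a)(t)}\Big|^2\le C\int_0^t\E\Big|\sqrt{(F_n^2)^{(L)}(s,0)}-\sqrt{\bar a(s)}\Big|^2\ud s .
\]
Let $n\to\infty$. By Lemma \ref{le:mu} with $\theta=0$, the left side tends to $\E|\sqrt{A(t)}-\sqrt{\bar A(t)}|^2$. On the right side, $F_n$ is replaced by $\sigma(u)$. Next,
\[
\E\Big|\sqrt{(\sigma(u)^2)^{(L)}(s,0)}-\sqrt{(\sigma(\bar u)^2)^{(L)}(s,0)}\Big|^2\le C\,d(s),
\]
and $(\sigma(\bar u)^2)^{(L)}(s,0)\to\bar a(s)$ in $L^1(\Omega)$ as $L\to\infty$, by the ergodic theorem. Hence
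\[
\E\big|\sqrt{A(t)}-\sqrt{\bar A(t)}\big|^2\le C\int_0^td(s)\,\ud s .
\]
The function $\bar A$ is deterministic and bounded on $[0,T]$. Subtracting the equations for $u$ and $\bar u$, we obtain
\[
d(t)\le C\int_0^tk_0(t-s)\sup_{r\le s}d(r)\,\ud s .
\]
Therefore $d=0$ and $u=\bar u$.

In all four cases, every limit point has the law found in Step 1. So the whole sequence converges. The moments converge by \eqref{e:bounds}.
\end{proof}

\section{The heat equation without renormalisation}\label{se:fixed}

Fix $H\in(0,1/4]$. Let $W^\e$ be the noise \eqref{e:qfrac} with $\lambda=1$, and write $q_\e$ for its spectral density. Any other fixed $\lambda\ne0$ can be absorbed into $\sigma$. Let $\sigma\in C^1(\R)$ be Lipschitz, and let $u_0$ be bounded and measurable. The noise is smooth in space, so
\begin{equation}\label{e:she}
\partial_tu^\e=\partial_x^2u^\e+\sigma(u^\e)\dot W^\e,\qquad u^\e(0,\cdot)=u_0,
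\end{equation}
has a unique mild solution whose moments are bounded on each strip $[0,T]\times\R$. For a test function $\varphi$, the process
\begin{equation}\label{e:M}
M^\e_t(\varphi)=\langle u^\e_t-u_0,\varphi\rangle-\int_0^t\langle u_s^\e,\varphi''\rangle\,\ud s
\end{equation}
is a martingale with quadratic variation $\int_0^t\|\varphi\sigma(u_s^\e)\|_{q_\e}^2\ud s$.

We recall the limit process. Let $\cX$ be the set of measurable functions $\R\to[0,1]$, with the weak-$*$ topology of $L^\infty(\R)$. It is compact and metrisable. Under $\mathbf E_{\mathbf x}$, let $\Xi_t$ be the set of positions at time $t$ of coalescing Brownian motions with generator $\partial_x^2$, started from $\mathbf x=(x_1,\dots,x_k)$. The \emph{continuum voter model} \cite{Evans,DEFKZ,HOV} is the continuous $\cX$-valued Markov process $U$ such that, for all $k$ and all test functions $\varphi_i$,
\begin{equation}\label{e:dual}
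\E\Big[\prod_{i=1}^k\langle U_{s+t},\varphi_i\rangle\,\Big|\,U_r,\ r\le s\Big]=\int_{\R^k}\prod_{i=1}^k\varphi_i(x_i)\;\mathbf E_{\mathbf x}\Big[\prod_{y\in\Xi_t}U_s(y)\Big]\ud\mathbf x .
\end{equation}
By the Stone--Weierstrass theorem, \eqref{e:dual} and $U_0$ determine its law.

\begin{theorem}\label{th:fixed}
Let $0<H\le1/4$. Let $I=(a,b)$, with $-\infty\le a<b\le\infty$, be a connected component of $\{\sigma\ne0\}$. Assume that $u_0$ takes values in the closure $\bar I$, and that $\sigma'$ has at most countably many zeros in $\bar I$. Then the following hold as $\e\to0$.
\begin{enumerate}[label=(\roman*)]
\item If $a$ and $b$ are finite, then $(u^\e-a)/(b-a)$ converges in law to the continuum voter model started from $(u_0-a)/(b-a)$. The convergence holds in $C([0,\infty);\cX)$ and in $L^2_{\mathrm{loc}}([0,\infty)\times\R)$.
\item If exactly one endpoint of $I$ is finite, then $u^\e$ converges to that endpoint in measure on $\Omega\times[0,T]\times D$, for every $T>0$ and every compact interval $D$.
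\item If $I=\R$, then $\sup_{t\le T}\int_D|u^\e(t,x)|\,\ud x\to\infty$ in probability, for every $T>0$ and every compact interval $D$ of positive length.
\end{enumerate}
\end{theorem}

\begin{remark}[Comparison with known results]\hfill
\begin{enumerate}
\item The coefficients $\sin u$, $u$ and $2+\sin u$ illustrate the three cases. Some condition on $\sigma'$ is needed, since a constant $\sigma$ gives a Gaussian limit for every $H>0$.
\item For $H>1/4$, the solutions constructed in \cite{HHLNT,HW} are continuous. The limit in (i) takes only the values $a$ and $b$. So the nature of the solution changes at $H=1/4$, and the critical index belongs to the lower regime.
\item In Theorem \ref{th:weak}, a critical point of $\sigma$ is a trap for SHE, because $\sigma'\sigma$ vanishes there. With fixed coupling it is not: only the zeros of $\sigma$ survive.
\end{enumerate}
\end{remark}

We first note that $u^\e$ takes values in $\bar I$. This is the usual maximum principle. Let $\phi=1/\cosh$, so that $\phi''\le\phi$. Then $u^\e$ is also the variational solution of \eqref{e:she} in $L^2(\phi\,\ud x)$. If $b<\infty$, It\^o's formula for the squared positive part (see \cite{Krylov}) gives
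\[
\E\langle(u_t^\e-b)_+^2,\phi\rangle\le\big(1+R(0)\operatorname{Lip}(\sigma)^2\big)\int_0^t\E\langle(u_s^\e-b)_+^2,\phi\rangle\,\ud s .
\]
Hence $u^\e\le b$. In the same way $u^\e\ge a$.

All three parts of the theorem rest on the next proposition. It says that the solution sits at the zeros of $\sigma$ for as long as it stays locally bounded in $L^1$.

\begin{proposition}\label{pr:collapse}
Make the assumptions of Theorem \ref{th:fixed}. Let $J$ and $D$ be compact intervals with $J$ in the interior of $D$. For $T>0$ and $N>\int_D|u_0|$, put
\[
\tau=T\wedge\inf\Big\{t:\int_D|u^\e(t,x)|\,\ud x\ge N\Big\}.
\]
Let $f$ be a bounded continuous function that vanishes at the finite endpoints of $I$. Then
\[
\lim_{\e\to0}\E\int_0^\tau\!\!\int_J|f(u^\e(t,x))|\,\ud x\,\ud t=0 .
\]
\end{proposition}

\begin{proof}
The idea is to compare two facts. The stochastic integral stays bounded only if $\sigma(u)$ has $1/2-H$ derivatives. On the other hand, wherever $\sigma(u)\ne0$, the noise gives $u$ increments of size $h^H$ at scale $h$. For $H\le1/4$ these facts are incompatible.

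Choose a smooth $\varphi$, supported in $D$ and equal to $1$ near $J$. Put $v_t=\varphi u_t^\e$ and $G_t=\varphi\sigma(u_t^\e)$. Constants may depend on $\varphi$, $N$ and $T$.

\emph{Step 1. Uniform estimates.} By \eqref{e:M}, the martingale $M^\e(\varphi)$ is bounded by a constant up to time $\tau$. Therefore
\begin{equation}\label{e:G}
\E\int_0^\tau\|G_t\|_{q_\e}^2\,\ud t\le C .
\end{equation}
Let $S(\xi)=\E\int_0^\tau|\hat v_t(\xi)|^2\ud t$. Up to time $\tau$ we have $|\hat v_t|\le C$, so $S\le C$.

Let $|\xi|\ge1$, and test \eqref{e:she} with $\varphi e^{-i\xi\cdot}$. The drift of $\hat v_t(\xi)$ is $-\xi^2\hat v_t(\xi)+r_t$, where $|r_t|\le C|\xi|$ for $t\le\tau$. Apply It\^o's formula to $|\hat v_t(\xi)|^2$ and use $2|r_t\hat v_t|\le\xi^2|\hat v_t|^2+C$. This gives
\[
\xi^2S(\xi)\le C+\E\int_0^\tau\|e^{-i\xi\cdot}G_t\|_{q_\e}^2\,\ud t .
\]
The function $q_1$ is globally H\"older continuous of order $1-2H$. By scaling,
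\[
q_\e(\eta-\xi)\le q_\e(\eta)+C|\xi|^{1-2H},
\]
uniformly in $\e$. Also $\|G_t\|_{L^2}^2\le C(1+\|v_t\|_{L^2}^2)$. Let $\Sigma=\int S\,\ud\xi$, which is finite for each $\e$. Using \eqref{e:G}, we find
\[
S(\xi)\le C(1+\Sigma)|\xi|^{-1-2H}\qquad\text{for }|\xi|\ge1 .
\]
Thus $\Sigma\le CL+C(1+\Sigma)L^{-2H}$ for all $L\ge1$. A large $L$ gives $\Sigma\le C$. We conclude that
\begin{equation}\label{e:reg}
S(\xi)\le C(1+|\xi|)^{-1-2H},\qquad\E\int_0^\tau\|\Delta_hv_t\|_{L^2}^2\,\ud t\le C|h|^{2H}.
\end{equation}

\emph{Step 2. An occupation measure.} Let $\mathcal V$ be the space of functions in $L^2(\R)$ that vanish where $\varphi$ does. Define finite measures on $\mathcal V$ by
\[
\sP_\e(\,\cdot\,)=\E\int_0^\tau\one_{\{v_t\in\,\cdot\,\}}\,\ud t .
\]
They are tight, by \eqref{e:reg} and Rellich's theorem. Let $\sP$ be a weak limit along a sequence $\e\to0$. For $\sP$-almost every $v$, the values of $v$ on $J$ lie in $\bar I$. The functional $v\mapsto\int_J|f(v)|$ is bounded and continuous. So it suffices to prove that
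\begin{equation}\label{e:zero}
\sigma(v(x))=0\quad\text{for almost every }(v,x)\text{ with respect to }\mathsf Q:=\sP\otimes\one_J\,\ud x .
\end{equation}

The map $v\mapsto G=\varphi\sigma(v/\varphi)$, with $G=0$ where $\varphi=0$, is Lipschitz on $\mathcal V$. Moreover $q_\e\to q_0=|\xi|^{1-2H}$ locally uniformly. By lower semicontinuity, \eqref{e:G} and \eqref{e:reg} give
\begin{equation}\label{e:Pbounds}
\int\big(\|G\|_{L^2}^2+\|G\|_{q_0}^2\big)\ud\sP<\infty,\qquad\int\|\Delta_hv\|_{L^2}^2\,\ud\sP\le C|h|^{2H}.
\end{equation}

\emph{Step 3. Small increments.} We claim that
\begin{equation}\label{e:littleo}
|h|^{-H}\Delta_hv\to0\quad\text{in }L^1(\mathsf Q)\text{ as }h\to0 .
\end{equation}
This is the step that uses $H\le1/4$. Since $2H\le1-2H$,
\[
|h|^{-2H}|e^{ih\xi}-1|^2\le C|\xi|^{2H}\le C(1+q_0(\xi)).
\]
The left side tends to zero for each $\xi$. By \eqref{e:Pbounds} and dominated convergence, $|h|^{-H}\Delta_hG\to0$ in $L^2(\mathsf Q)$.

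For $x\in J$ and small $h$,
\[
\Delta_hG=\Delta_hv\int_0^1\sigma'(v+r\Delta_hv)\,\ud r ,
\]
and the integral converges to $\sigma'(v)$ in $\mathsf Q$-measure. So $|h|^{-H}\Delta_hv\to0$ in measure on the set $\{\sigma'(v)\ne0\}$.

Up to a null set, the complement is a countable union of level sets $\{v(x)=z\}$. For each $z$, continuity of translations in $L^1$, applied to $\one_{\{v=z\}}$, gives
\[
\mathsf Q\big(v(x)=z,\ v(x+h)\ne z\big)\to0 .
\]
So $|h|^{-H}\Delta_hv\to0$ in measure on the complement too. By \eqref{e:Pbounds} this family is bounded in $L^2(\mathsf Q)$, and \eqref{e:littleo} follows.

\emph{Step 4. The noise must vanish.} Choose a nonzero $\chi\in C_c^\infty((-1,1))$ with $\int\chi=0$. For a function $\zeta$ write $\zeta_{h,x}(y)=h^{-1}\zeta((y-x)/h)$. For $x\in J$ and small $h>0$, put
\[
X=h^{-H}\langle v,\chi_{h,x}\rangle,\qquad X'=h^{-H}\langle v,(\chi'')_{h,x}\rangle .
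\]
Both $\chi$ and $\chi''$ have integral zero. So \eqref{e:littleo} shows that $X$ and $X'$ tend to zero in $L^1(\mathsf Q)$ as $h\to0$.

Along the solution we have $\ud X=h^{-2}X'\,\ud t+h^{-H}\ud M^\e(\chi_{h,x})$. Apply It\^o's formula to $\sqrt{1+X^2}$ up to time $\tau$. Take expectations, multiply by $2h^2$ and integrate over $x\in J$. Since $\int_J|X|\,\ud x\le Ch^{-H}$ at time $\tau$, we get
\[
\int\!\!\int_J\frac{h^{2-2H}\|\chi_{h,x}G\|_{q_\e}^2}{(1+X^2)^{3/2}}\,\ud x\,\ud\sP_\e\le Ch^{2-H}+2\int\!\!\int_J|X'|\,\ud x\,\ud\sP_\e .
\]
Let $\e\to0$ with $h$ fixed. The inequality passes to $q_0$ and $\sP$, by lower semicontinuity on the left and uniform integrability on the right.

Next, pair $\chi_{h,x}G$ with $h\chi_{h,x}$ and use the Cauchy--Schwarz inequality in Fourier variables:
\[
\langle G,(\chi^2)_{h,x}\rangle^2\le C\|\chi_{h,x}G\|_{q_0}^2\int_\R h^2|\hat\chi(h\xi)|^2|\xi|^{2H-1}\ud\xi=Ch^{2-2H}\|\chi_{h,x}G\|_{q_0}^2 .
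\]
Consequently
\[
\int\frac{\langle G,(\chi^2)_{h,x}\rangle^2}{(1+X^2)^{3/2}}\,\ud\mathsf Q\le Ch^{2-H}+C\int|X'|\,\ud\mathsf Q .
\]
As $h\to0$, the right side tends to zero. The integrand on the left converges in measure to $\|\chi\|_{L^2}^4G(x)^2$. Fatou's lemma gives \eqref{e:zero}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:fixed}]
\emph{Step 1. Parts (ii) and (iii).} If $I=\R$, take $f=1$ in Proposition \ref{pr:collapse}. Then $\E\tau\to0$ for every large $N$, which proves (iii).

For (ii), suppose by symmetry that $I=(a,\infty)$. With $\phi=1/\cosh$, the process $e^{-t}\langle u_t^\e-a,\phi\rangle$ is a nonnegative supermartingale. By the maximal inequality, $\PP(\tau<T)\to0$ as $N\to\infty$, uniformly in $\e$. Proposition \ref{pr:collapse} with $f(z)=|z-a|\wedge1$ now proves (ii).

\emph{Step 2. Tightness in part (i).} After an affine change of variable, $I=(0,1)$. Then $\tau=T$ for large $N$. For every compact interval $J$, Proposition \ref{pr:collapse} gives
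\begin{equation}\label{e:sep}
\E\int_0^T\!\!\int_J\big(u^\e(1-u^\e)+|\sigma(u^\e)|\big)\,\ud x\,\ud t\to0 .
\end{equation}

Let $\varphi\in C_c^\infty(\R)$ and $0<\ell\le1$. Using a smooth partition of unity, write $\varphi=\sum_j\varphi_j$, where $\varphi_j$ is supported in $[(j-1)\ell,(j+1)\ell]$ and
\[
\sum_j|\varphi_j|=|\varphi|,\qquad\|\varphi_j\|_{L^1}\le C\ell,\qquad\|\varphi_j''\|_{L^1}\le C/\ell .
\]
There are at most $C/\ell$ nonzero terms. Let $\varsigma$ be a bounded stopping time, and let $Z_j$ be the increment of $M^\e(\varphi_j)$ over $[\varsigma,\varsigma+\ell^2]$. Since $0\le u^\e\le1$, \eqref{e:M} gives $|Z_j|\le C\ell$. We use this bound for $\E[Z_iZ_j]$ when $|i-j|\le2$. For the other pairs we use the covariation and \eqref{e:R}. The result is
\[
\E\Big|\sum_jZ_j\Big|^2\le C\ell+C\ell^2\iint_{|x-y|\ge\ell}|\varphi(x)||x-y|^{2H-2}\,\ud x\,\ud y\le C\ell .
\]
By Aldous's criterion, the continuous processes $\langle u^\e,\varphi\rangle$ are tight. Hence $u^\e$ is tight in $C([0,\infty);\cX)$. Let $U$ be a limit point.

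Mollification in space is a continuous map from $C([0,\infty);\cX)$ to $L^2_{\mathrm{loc}}$. By \eqref{e:reg}, it approximates $u^\e$ in mean square, uniformly in $\e$. So the convergence to $U$ also holds in $L^2_{\mathrm{loc}}$. By \eqref{e:sep}, almost surely
\begin{equation}\label{e:01}
U_t(x)\in\{0,1\}\quad\text{for almost every }(t,x).
\end{equation}

\emph{Step 3. A boundary value problem for the moments.} Let $\Phi=\varphi_1\otimes\dots\otimes\varphi_k$, where the $\varphi_i\in C_c^\infty(\R)$ have disjoint supports. Apply It\^o's formula to $\prod_i\langle u_t^\e,\varphi_i\rangle$. By \eqref{e:R}, the covariation terms are at most $C\int_0^t\int_J|\sigma(u^\e)|$ for some compact $J$. By \eqref{e:sep} they vanish in the limit. Therefore
\begin{equation}\label{e:mp}
\langle U_t^{\otimes k},\Phi\rangle-\int_0^t\langle U_r^{\otimes k},\Delta\Phi\rangle\,\ud r
\end{equation}
is a martingale, where $\Delta$ is the Laplacian on $\R^k$.

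Fix $s\ge0$, $\vartheta>0$ and a bounded measurable function $Z$ of $(U_r)_{r\le s}$. Define bounded symmetric functions
\begin{align*}
m_k(\mathbf x)&=\int_0^\infty e^{-\vartheta t}\,\E\Big[Z\prod_{i=1}^kU_{s+t}(x_i)\Big]\ud t,\\
m_k^*(\mathbf x)&=\int_0^\infty e^{-\vartheta t}\,\E\Big[Z\,\mathbf E_{\mathbf x}\prod_{y\in\Xi_t}U_s(y)\Big]\ud t .
\end{align*}
In the chamber $\mathcal W=\{x_1<\dots<x_k\}$, both are distributional solutions of
\begin{equation}\label{e:pde}
(\vartheta-\Delta)m_k=\E\Big[Z\prod_{i=1}^kU_s(x_i)\Big].
\end{equation}
For $m_k$ this follows from \eqref{e:mp}. For $m_k^*$ it follows from the strong Markov property at the first collision, before which the particles move independently.

Let $\mathbf x'$ be $\mathbf x$ with $x_{i+1}$ removed. For every $L$ and $i$,
\begin{equation}\label{e:bc}
\lim_{r\to0}\frac1r\int_{\{|\mathbf x|\le L,\ 0<x_{i+1}-x_i<r\}}|m_k(\mathbf x)-m_{k-1}(\mathbf x')|\,\ud\mathbf x=0 .
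\end{equation}
Indeed, \eqref{e:01} gives $|U(x)U(y)-U(x)|\le|U(y)-U(x)|$, and translations are continuous in $L^1_{\mathrm{loc}}$. The functions $m_k^*$ also satisfy \eqref{e:bc}. This is because two particles that start at distance less than $r$ have coalesced by any fixed time $t>0$ with probability tending to one.

\emph{Step 4. Uniqueness.} We prove by induction that $m_k=m_k^*$ almost everywhere. Let $d=m_k-m_k^*$. By \eqref{e:pde}, $(\vartheta-\Delta)d=0$ in $\mathcal W$. For $k=1$ there is no boundary, and the Fourier transform gives $d=0$.

Let $k\ge2$. By \eqref{e:bc} and the induction hypothesis, the integral of $|d|$ over the part of a fixed ball within distance $r$ of $\partial\mathcal W$ is $o(r)$. Let $\zeta\in C_c^\infty(\R^k)$ be antisymmetric, so that it vanishes on $\partial\mathcal W$. Let $\eta$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Test the equation for $d$ with
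\[
\zeta(\mathbf x)\prod_{i=1}^{k-1}\eta\Big(\frac{x_{i+1}-x_i}r\Big).
\]
The terms in which a derivative falls on the cutoff are supported within distance $Cr$ of $\partial\mathcal W$. There $|\zeta|\le Cr$, so these terms are bounded by $C/r$. Their contribution therefore vanishes as $r\to0$, and
\[
\int_{\mathcal W}d\,(\vartheta-\Delta)\zeta\,\ud\mathbf x=0 .
\]
This says that the antisymmetric extension of $d|_{\mathcal W}$ is a bounded function annihilated by $\vartheta-\Delta$ on all of $\R^k$. Hence it is zero.

Finally, integrate $m_k=m_k^*$ against arbitrary test functions $\varphi_1\otimes\dots\otimes\varphi_k$ and invert the Laplace transform. Both sides are continuous in $t$, so we obtain \eqref{e:dual}. Every limit point is thus the continuum voter model started from $u_0$. This proves (i).
\end{proof}

\appendix
\section{Some results on the fundamental solution}\label{ap}

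For $t>0$ and $\theta\in\R$, put
\[
P_t(\xi,\theta)=\int_0^t\hat Y_s(\xi+\theta)\hat Y_s(\xi)\,\ud s,\qquad
\Lambda_t(\theta)=\begin{cases}c & \text{in case (L)},\\ \int_0^ta(s)\,\ud s & \text{in case (M)},\\ \frac12\int_0^t\cos(\theta s)\,\ud s & \text{in case (C)},\\ \frac t2\,\one_{\{\theta=0\}} & \text{in case (F)}.\end{cases}
\]
In the first three cases, $\Lambda_t(\theta)=\int_{[0,t]\times\R}e^{-i\theta y}\mu(\ud s,\ud y)$ with $\mu$ as in \eqref{e:mu}.

\begin{lemma}\label{le:kernel}\hfill
\begin{enumerate}[label=(\roman*)]
\item As $|\xi|\to\infty$, $P_t(\xi,\theta)/w(\xi)\to\Lambda_t(\theta)$. In case (F) the convergence is uniform for $\theta$ in compact subsets of $\R\setminus\{0\}$. Moreover, \eqref{e:w} holds.
\item There is $\delta_1>0$ such that, for $t,t'\le T$,
\[
\|Y_{t-\cdot}(x-\cdot)-Y_{t'-\cdot}(x'-\cdot)\|_{L^2([0,T]\times\R)}\le C\big(|t-t'|+|x-x'|\big)^{\delta_1}.
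\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\omega'=|\xi+\theta|^{\alpha/\beta}$, so that $\omega'/\omega\to1$. We use \eqref{e:Y} and \eqref{e:g} in each case.

Suppose that $\beta<2$ and $\gamma\le1/2$. Then $\omega^{1-2\beta-2\gamma}=|\xi|^{-m}$, and
\[
P_t(\xi,\theta)=(1+o(1))\,|\xi|^{-m}\int_0^{\omega t}g(r)\,g(r\omega'/\omega)\,\ud r .
\]
If $\gamma<1/2$, then $g\in L^2(0,\infty)$, and the integral tends to $\int_0^\infty g^2$ by continuity of dilations. If $\gamma=1/2$, then $g(r)\sim(\pi r)^{-1/2}$, and the integral is asymptotic to $\pi^{-1}\log\omega=\frac\alpha{\pi\beta}\log|\xi|$.

Suppose that $\beta<2$ and $\gamma>1/2$, or that $\beta=2$ and $\gamma>1$. Then $m=2\alpha$, and $|g(r)|\le Cr^{\gamma-1}$ for all $r>0$. By dominated convergence,
\[
|\xi|^\alpha\hat Y_s(\xi)=\omega^{1-\gamma}g(\omega s)\to\frac{s^{\gamma-1}}{\Gamma(\gamma)}\quad\text{in }L^2(0,t).
\]

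Suppose that $\beta=2$ and $\gamma<1$. Then $g$ is bounded, and $g(r)-\sin(r-\pi\gamma/2)\to0$. Hence
\[
|\xi|^mP_t(\xi,\theta)=\frac12\int_0^t\cos\big((\omega'-\omega)s\big)\,\ud s+o(1),
\]
locally uniformly in $\theta$. The difference $|\omega'-\omega|$ tends to $0$ if $\alpha<2$ and to $|\theta|$ if $\alpha=2$. If $\alpha>2$, it tends to infinity, uniformly on compact subsets of $\{\theta\ne0\}$.

Finally, suppose that $\beta=2$ and $\gamma=1$. Then $g(r)=1-\cos r$, and $m=2\alpha<3$ forces $\alpha<2$. The same computation gives the limit $3t/2$.

The bound \eqref{e:w} follows by taking $\theta=0$, since $P_T(\xi,0)$ is locally bounded in $\xi$.

(ii) Let $\rho=|t-t'|+|x-x'|$. By \eqref{e:w} we may assume that $\rho\le1$. Put $p_b(s)=s^{b-1}\one_{\{s>0\}}/\Gamma(b)$. The series for $E_{\beta,\beta+\gamma}$ shows that, as functions of time,
\[
\hat Y(\xi)=p_{\beta+\gamma}-|\xi|^\alpha\,p_\beta*\hat Y(\xi).
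\]
Translations of $p_\beta$ are H\"older continuous in $L^1_{\mathrm{loc}}$. Translations of $p_{\beta+\gamma}$ are H\"older continuous in $L^2_{\mathrm{loc}}$, because $\beta+\gamma>1/2$. Let $f$ be the difference in (ii). Young's inequality, the bound $|e^{i\xi x}-e^{i\xi x'}|\le|\xi|\rho$ and \eqref{e:w} give, for some $\delta_0>0$,
\[
\int_0^T|\hat f(s,\xi)|^2\,\ud s\le C\min\big\{w(\xi),\ (1+|\xi|)^{2\alpha+2}\rho^{\delta_0}\big\}.
\]
Bound the minimum by a geometric mean with a small weight on the second entry. Since $m>1$, the result is integrable in $\xi$. This proves (ii).
\end{proof}

\begin{lemma}\label{le:mu}
Assume \eqref{e:N}, and let $\mu_n$ be given by \eqref{e:mun}. For all $t>0$ and $\theta\in\R$,
\[
\int_0^t\hat\mu_n(s,\theta)\,\ud s\to K\Lambda_t(\theta).
\]
In case (F) the convergence is uniform on compact subsets of $\R\setminus\{0\}$. In the other cases, $\mu_n(s,y)\,\ud s\,\ud y\to K\mu$ weakly on $[0,t]\times\R$.
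\end{lemma}

\begin{proof}
By Plancherel's identity,
\[
\int_0^t\hat\mu_n(s,\theta)\,\ud s=\frac1{2\pi}\int_\R q_n(\xi+\theta)q_n(\xi)P_t(\xi,\theta)\,\ud\xi .
\]
By \eqref{e:w}, $|P_t(\xi,\theta)|\le Cw(\xi)$, locally uniformly in $\theta$. By \eqref{e:q},
\[
|q_n(\xi+\theta)-q_n(\xi)|\le\psi_n(\theta)+2\sqrt{\psi_n(\theta)\psi_n(\xi)} .
\]
So replacing $q_n(\xi+\theta)$ by $q_n(\xi)$ causes an error that tends to zero, locally uniformly in $\theta$.

The measures $\frac1{2\pi}q_n^2w\,\ud\xi$ have total mass tending to $K$, and their mass on each compact set tends to zero. The first two claims therefore follow from Lemma \ref{le:kernel}(i).

In cases (L), (M) and (C), L\'evy's continuity theorem shows that $\mu_n([0,t']\times\cdot\,)\to K\mu([0,t']\times\cdot\,)$ weakly for every $t'>0$. This gives tightness on $[0,t]\times\R$ and identifies the limit.
\end{proof}

\end{document}
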